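\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{restated}{Theorem \ref{main}}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Asymptotically Optimal Cycle Covers and\\ Graphic TSP Tours in Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $d$-regular digraph on $n$ vertices has a cycle cover with at most $(1+o(1))\frac nd$ cycles, where the error term tends to zero as $d$ grows, uniformly in $n$. It follows that every connected $d$-regular graph has a tour with at most $(1+\frac{2+o(1)}{d})n$ edges. For regular oriented graphs and regular bipartite graphs we obtain $(1+o(1))\frac{n}{2d}$ cycles. All of these constants are best possible, and the results confirm the directed Magnant--Martin conjecture of Lo, Patel and Y{\i}ld{\i}z asymptotically. They come from a single theorem, which says that only small, nearly isolated vertex sets can force $\Omega(n/d)$ cycles.
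\end{abstract}

\section{Introduction}

\subsection{Motivation and Related Work}

A \emph{tour} of a connected graph is a closed walk through all vertices, and Graphic TSP asks for a shortest one. A standard way to build a short tour is to start from a \emph{cycle cover}, a spanning collection of vertex-disjoint cycles, and to join its cycles. Karp and Ravi \cite{KR} did this for regular bipartite graphs, obtaining $\frac97n$ edges in degree $3$ and $(\frac97+\frac1{21(d-2)})n$ edges in degree $d\ge4$. Van Zuylen \cite{vZ} improved the first bound to $\frac54n$. The question behind this approach is how few cycles are needed to cover a $d$-regular graph. Disjoint cliques need $\frac n{d+1}$, and disjoint copies of $K_{d,d}$ need $\frac n{2d}$.

Vishnoi \cite{Vi} found covers with $O(n/\sqrt{\log d})$ cycles, where a doubled edge counts as a cycle. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite{C1} improved this to $O(n\log d/d)$, also for digraphs. As far as we know, this is the best published bound valid for all $n$ and $d$. Working with paths in place of cycles, Feige, Ravi and Singh \cite{FRS} obtained tours of length $(1+O(1/\sqrt d))n$, and Christoph et al.\ \cite{C2} obtained $(1+O(1/d))n$. The rotation method of \cite{C2} applies neither to digraphs nor to cycle covers.

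Sharp bounds are known when $d$ is linear in $n$. In that range Gruslys and Letzter \cite{GL} proved that $\frac n{d+1}$ cycles suffice. Lo, Patel and Y{\i}ld{\i}z \cite{LPY} extended this to digraphs, and obtained $\frac n{2d+1}$ for oriented graphs. They conjectured that both bounds hold for all $d$ if cycles are replaced by paths, which strengthens a conjecture of Magnant and Martin \cite{MM}. For graphs of at least polylogarithmic degree, Letzter, Methuku and Sudakov \cite{LMS} cover all but $o(n)$ vertices with $\frac n{d+1}$ cycles.

We determine the asymptotics with no relation between $n$ and $d$. Our digraphs have no loops or parallel arcs. A digraph is $d$-regular if all in- and out-degrees are $d$, and \emph{oriented} if it has no $2$-cycle.

\begin{theorem}\label{main}
For every $\eps>0$ there is $d_0$ with the following property. Let $G$ be a $d$-regular digraph on $n$ vertices with $d\ge d_0$, and let $1\le s\le d/\eps$. If at least $\eps d|U|$ arcs leave every set $U$ of at most $s$ vertices, then $G$ has a cycle cover with at most $(1+\eps)n/s$ cycles.
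\end{theorem}

In the corollaries, $o(1)$ tends to zero as $d\to\infty$, uniformly in $n$.

\begin{corollary}\label{covers}
The following bounds hold on $n$ vertices, and each leading constant is best possible.
\begin{enumerate}
\item A $d$-regular digraph has a cycle cover with at most $(1+o(1))\frac nd$ cycles.
\item A $d$-regular oriented graph has a cycle cover with at most $(1+o(1))\frac n{2d}$ cycles.
\item For even $d$, a $d$-regular graph has a $2$-factor with at most $(1+o(1))\frac nd$ cycles.
\item In a $d$-regular bipartite graph, every perfect matching extends to a $2$-factor with at most $(1+o(1))\frac n{2d}$ cycles.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{tours}
Every connected $d$-regular graph on $n$ vertices has a tour with at most $(1+\frac{2+o(1)}d)n$ edges, and the constant $2$ is best possible. If the graph is triangle-free, in particular if it is bipartite, $(1+\frac{1+o(1)}d)n$ edges suffice. If it has no $K_{t,t}$, for fixed $t$, then $(1+\frac{o(1)}d)n$ edges suffice.
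\end{corollary}

These are existence results, and we do not claim a polynomial-time algorithm. We also do not claim that the tour bound for triangle-free graphs is tight.

\subsection{Overview}

As in \cite{KR,Vi}, tours come from the following standard fact. It is proved by contracting the cycles and doubling a spanning tree of the resulting graph.

\begin{prop}\label{double}
A connected graph with a cycle cover of $k$ cycles, doubled edges allowed, has a tour with $n+2(k-1)$ edges.
\end{prop}

We grow a system of disjoint paths in small random rounds, in the manner of R\"odl's nibble \cite{Ro}. The difficulty is that the paths must remain extendable to a cycle cover. Approximate regularity of the remaining graph does not ensure this, and a random round disturbs far more than $n/d$ vertices. Our main tool, Lemma \ref{round}, alters a small fraction of a random round so that an \emph{exactly} doubly stochastic matrix survives. Its proof minimizes a potential and counts the directions in which the Hessian is negative. This idea is adapted from discrepancy theory and iterated rounding \cite{BF,Ba,BLV}.

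Section \ref{proc} describes the procedure, and Section \ref{account} counts its cycles. Arcs in many alternating $4$-cycles allow cycles to be merged until each has about $s$ vertices' worth of paths. Arcs in few such $4$-cycles rarely form short cycles at all. Section \ref{ext} derives the corollaries. The appendices contain the potential arguments.

\section{A Contraction Procedure for Regular Digraphs}\label{proc}

\subsection{Overview}

Matrices are indexed by vertices, and their positions are called arcs. A \emph{line} is a row or a column. The arc $(a,b)$ \emph{meets} row $a$ and column $b$, so a set of arcs is also a bipartite graph on the lines. We write $|Y|$ for the sum of the entries of $Y$, and $y_v$ for its sum on the line $v$. Cycle covers are permutation matrices supported on $G$. By Birkhoff's theorem, every doubly stochastic matrix is the expectation of a random permutation matrix within its support.

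The procedure is governed by a decreasing \emph{level} $K$. At level $K$ there are about $Kn/d$ paths, and the weight between their ends is spread as in a $K$-regular digraph. Throughout, $K$ exceeds a large absolute constant, and
\[
L=\log K,\qquad \theta=1/K,\qquad \tau=L^{-4},\qquad \zeta=\zeta(K)=e^{-L^7},\qquad K'=Ke^{-\tau-4\tau^2}.
\]
Subscripts and primes on these symbols refer to the corresponding level.

\subsection{States}

A \emph{linear forest} $F$ is a spanning collection of disjoint directed paths, possibly single vertices. A line is \emph{free} if no arc of $F$ meets it. An arc $e\notin F$ is \emph{available} if $F+e$ is a linear forest. Such an arc leads from the end of a path $Q$ to the start of another path $Q'$. Its \emph{closer} $e^*$ leads from the end of $Q'$ to the start of $Q$.

\begin{definition}
A \emph{state} at level $K$ consists of the following.
\begin{enumerate}
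\item A linear forest $F$ with $m$ paths.
\item A set $A$ of at most $L^{100}\theta m$ available arcs, no two touching the same path, with values $0<x_e\le1-\zeta$. Put $z_v=1-x_e$ if $e\in A$ meets the free line $v$, and $z_v=1$ on the other free lines. For an available arc $f$ meeting $u,v$, let $q_f$ be $z_uz_v$, multiplied by $1-x_e$ if $f=e^*$ for some $e\in A$.
\item A matrix $0\le W\le\theta$ supported on available arcs. Put $Y_f=q_fW_f$.
\item A matrix $X\ge0$ such that $P=X+x+Y$ is doubly stochastic and the \emph{waste} $\sum_{f\notin F}X_f$ is at most $K\zeta m$.
\end{enumerate}
\end{definition}

The arcs of $A$ are partly chosen, and $q_f$ discounts the arcs that conflict with them. Summing the free rows gives $m\le K\zeta m+|A|+\theta m^2$, so $m\ge K/2$. A $d$-regular digraph has an \emph{initial state} at level $d$, in which $F=A=\emptyset$, $X=0$, and $W=1/d$ on all its arcs.

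\begin{definition}
Fix a cost matrix $c$, which is zero unless specified. A \emph{successor} of a state is a state at level $K'$ such that
\[
F'\supseteq F,\quad X'\ge X,\quad W'\le (K/K')W,\quad c\cdot P'=c\cdot P,\quad |m'-(1-\tau)m|\le\tau^2m,
\]
and such that $F'\setminus F$, $A'$ and $\supp(P'-X)$ lie in $A\cup\supp W$.
\end{definition}

\subsection{The Procedure}

The next lemma performs one round. It is proved in Appendix \ref{apB}.

\begin{lemma}\label{round}
Consider a state at level $K$ and a cost matrix.
\begin{enumerate}
\item[(a)] Let $R$ contain each arc $f$ independently with probability $1-e^{-\tau Y_f}$. A successor can be chosen as a function of $R$ so that $S=F'\setminus F$ satisfies $\E|R\triangle S|=O(\tau^2m)$.
\item[(b)] For every set $B$ of free rows there is a successor in which at most $e^{-\tau}|B|+O(\tau^2)(|B|+L^{200}\theta m)$ rows of $B$ are free.
\end{enumerate}
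\end{lemma}

Round $i$ lowers $L_i$ by about $\tau_i$. Comparison with integrals shows that any sequence of rounds ending at level $K$ satisfies
\begin{equation}\label{sums}
\sum\tau_i^2=O(L^{-3}),\qquad \sum\tau_i^2L_i^2=O(L^{-1}),\qquad \sum\tau_i^2L_i^{200}\theta_i=O(L^{200}\theta).
\end{equation}
In particular, the ratio $m/K$ changes only by a factor $1+O(L^{-3})$. From the initial state we get
\begin{equation}\label{size}
m=(1+O(L^{-3}))\,Kn/d .
\end{equation}

The last step uses the following lemma, proved in Appendix \ref{apC}.

\begin{lemma}\label{finish}
Let $P$ be doubly stochastic and $D$ a linear forest. Let $E$ be a set of arcs, disjoint from $D$, that meets at most $m_0$ lines and has $P_f\le1/K$ for all $f\in E$. Let $c$ be a cost matrix vanishing on $E$. Then some permutation $\sigma\subseteq\supp P$ satisfies
\[
c\cdot\sigma+\#\{\text{cycles of $\sigma$ contained in }D\cup E\}\le c\cdot P+O\bigl(m_0e^{-L^{1/8}}\bigr).
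\]
\end{lemma}

Now let $G,s,\eps$ be as in Theorem \ref{main}. Lowering $\eps$ weakens the hypothesis, so we may assume $\eps\le1/10$ and aim for $(1+O(\eps))n/s$ cycles. The hypothesis always holds for $s=d/2$, so we may assume $s\ge d/2$. Choose constants from right to left with
\[
1/d\ll p\ll\kappa\ll1/K_1\ll\delta\ll1/K_2\ll1/K_3\ll\eps .
\]
To \emph{run to level $K$} is to stop at the first level that is at most $K$. We replace each $K_i$ by the level actually reached, which changes it by a factor of at most $2$.

Call arcs $(a,b)$ and $(a',b')$ of $G$ \emph{partners} if $a\ne a'$, $b\ne b'$, and $(a,b')$ and $(a',b)$ are arcs of $G$. If partners lie on different cycles of a cover, replacing them by $(a,b')$ and $(a',b)$ merges these cycles. We call this a \emph{switch}. The procedure is as follows.

\begin{enumerate}
\item From the initial state, run rounds of type (a) to level $K_1$. Then thin the support of $Y$ (Section \ref{sparse}).
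\item Run rounds of type (a) to level $K_2$.
\item Run rounds of type (b) to level $K_3$, aimed at the paths that are still short.
\item Obtain a cycle cover from Lemma \ref{finish}, and make switches until none is possible.
\end{enumerate}

\section{Accounting for Short Cycles}\label{account}

Call an arc of $G$ \emph{dense} if it has at least $\kappa d^2$ partners, and \emph{sparse} otherwise. After comparing the rounds with independent sampling, we treat dense arcs, sparse arcs and short paths in turn. In this section $o(\cdot)$ refers to $d\to\infty$ with the other constants fixed.

\subsection{Comparing with independent sampling}

In a round of type (a), a free line $v$ is \emph{weak} if $y_v<1-\tau$, and \emph{hit} if an arc of $R$ meets it. There are at most $2|A|+2K\zeta m/\tau=O(\tau^2m)$ weak lines. During Step 1, a line is \emph{clean} if it is free and has never been weak or hit. An arc added to $F$ is \emph{clean} if it belongs to $R$ and both its lines were clean before that round.

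\begin{lemma}\label{clean}
At a level $K$ of Step 1 the following hold.
\begin{enumerate}
\item[(i)] In expectation, $O(L^{-3}m)$ free lines and $O(L^{-3}n)$ arcs of $F$ are not clean.
\item[(ii)] Given the history up to an earlier level $\tilde K$, any $j$ lines are all clean with probability at most $(1+O_j(L^{-3}))(K/\tilde K)^j$.
\item[(iii)] Any $j$ distinct arcs are all clean arcs of $F$ with probability at most $(1+O_j(L^{-3}))\bigl(\frac{1-K/d}{d}\bigr)^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A line that is hit and stays free meets an arc of $R\setminus S$. A line that is not weak avoids being hit with probability at most $e^{-\tau+\tau^2}$. So a round changes the expected fraction $\phi$ of unclean free lines to at most $(1+O(\tau^2))\phi+O(\tau^2)$, and \eqref{sums} gives the first claim. Round $i$ therefore adds $O(\tau_i^2m_i+\tau_iL^{-3}m_i)$ unclean arcs in expectation. Since $\sum\tau_im_i=O(n)$, this proves (i).

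If $j$ lines are not weak, the arcs meeting them have total $Y$-weight at least $j(1-\tau)-j^2\theta$. Hence none of them is hit with probability at most $e^{-j\tau+O(j^2\tau^2)}$. Multiplying over the rounds gives (ii).

In (iii) we may assume that no two of the arcs share a line. Prescribe the round in which each is added. An arc is in $R$ in round $i$ with probability at most $\tau_i/K_i$, independently of the arcs meeting the lines of the others. Its two lines must stay clean until then. As in (ii), the prescription has probability at most $1+O_j(L^{-3})$ times a product of $j$ factors $(\tau_i/K_i)(K_i/d)^2$. Now sum over prescriptions, using $\sum\tau_iK_i=(1+O(L^{-4}))(d-K)$.
\end{proof}

\subsection{Dense arcs}

Run to level $pd$, and put $\ell=\lceil1/(\eps p)\rceil$. Split the paths formed by the clean arcs into as few arc-disjoint subpaths of at most $\ell$ arcs as possible. These subpaths are the \emph{pieces}. An arc of $G$ is \emph{wide} if it has partners in at least $(1-2\eps)ps$ different pieces. The next lemma is the only place where expansion is used.

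\begin{lemma}\label{wide}
With probability $1-o(1)$ there are at most $(1+2\eps)pn$ pieces, and all but $o(nd)$ dense arcs are wide.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{size} and Lemma \ref{clean}(i). Put $\alpha=1-p$. For an arc $f$ with partner set $\Pi$, let $Z_1$ count the clean arcs in $\Pi$. Let $Z_2$ count the paths of $2$ to $\ell$ clean arcs whose first and last arcs, and no others, lie in $\Pi$. Then $Z_2\le Z_1\le d$, and at least $Z_1-Z_2$ pieces meet $\Pi$.

Consider a random walk on $G$ that is stopped with probability $p$ before each step. Let $h(a)$ be the probability that the walk from $a$ traverses an arc of $\Pi$. Put
\[
\mu_1=\frac\alpha d|\Pi|,\qquad \mu_2=\frac\alpha d\sum_{(a,b)\in\Pi}h(b).
\]
For fixed $k$ and $i=1,2$ we have $\E Z_i^k\le\mu_i^k+o(d^k)$. Indeed, Lemma \ref{clean}(iii) bounds the contribution of arc-disjoint $k$-tuples, and every outcome contains only $O_k(d^{k-1})$ other tuples. Markov's inequality with $k$ arbitrarily large gives $\E(Z_i-\mu_i)_+=o(d)$, uniformly in $f$.

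Let $\pi(e)\le d^2$ be the number of partners of $e$, so that $\sum_fZ_1=\sum_{e\text{ clean}}\pi(e)$. The expected number of clean arcs is $(\alpha+o(1))n$, and Lemma \ref{clean}(iii) bounds $\E\sum_{e\text{ clean}}(d^2-\pi(e))$ from above. Subtracting gives $\sum_f\E Z_1\ge\sum_f\mu_1-o(nd^2)$. Hence $\sum_f\E|Z_1-\mu_1|=o(nd^2)$. So, with probability $1-o(1)$, all but $o(nd)$ arcs $f$ satisfy $Z_1-Z_2\ge\mu_1-\mu_2-\eps ps$.

It remains to show that $\mu_1-\mu_2\ge(1-\eps)ps$ when $f$ is dense. For an arc $(a,b)$ of $G$, let $g_{ab}=1$ if $(a,b)\in\Pi$ and $g_{ab}=h(b)$ otherwise. Then $h(a)=\frac\alpha d\sum_bg_{ab}$. Summing over $a$ and using regularity gives
\[
\mu_1-\mu_2=\frac\alpha d\sum_{(a,b)\in\Pi}(1-h(b))=p\sum_ah(a).
\]
We may therefore assume $\sum h\le s$. Expanding the square gives
\begin{equation}\label{energy}
\frac1d\sum_{(a,b)}(g_{ab}-h(a))^2\le\frac1d\sum_{(a,b)}g_{ab}^2-\sum_ah(a)^2=\frac1d\sum_{(a,b)\in\Pi}(1-h(b)^2)\le4ps .
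\end{equation}
As in the proof of Cheeger's inequality, let $U=\{a:h(a)>t\}$ with $t$ uniform in $[1-\eps,1-\eps/2]$. By \eqref{energy}, at most $16psd/\eps^2\le\kappa d^2/2$ arcs of $\Pi$ start outside $U$. Thus $|U|\ge\kappa d/2$. At most $4psd/\eps$ arcs of $\Pi$ end outside $U$. Any other arc $(a,b)$ leaves $U$ with probability at most $\frac2\eps|g_{ab}-h(a)|$, and only if $a$ is one of the at most $2s$ vertices with $h(a)>1/2$.

By Cauchy--Schwarz and \eqref{energy}, for some $t$ only $O(\sqrt p\,sd/\eps)$ arcs leave $U$. This is less than $\eps d|U|$, because $s\le d/\eps$ and $p\ll\kappa$. The hypothesis forces $|U|>s$, and so $\sum h\ge(1-\eps)s$.
\end{proof}

\subsection{Sparse arcs}\label{sparse}

Let $F_1$ be the forest at level $K_1$. We call its $m_1$ paths \emph{units}.

\begin{lemma}\label{good}
There is an outcome of the rounds of Step 1 with at most $(1+2\eps)pn$ pieces, in which all but $m_1/L_1$ free lines can be declared \emph{good} so that:
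\begin{enumerate}
\item[(i)] every dense arc between good lines is wide;
\item[(ii)] the sparse arcs between good lines form a bipartite graph $\Lambda$ with maximum degree at most $K_1^{1.1}$ and no cycle of length at most $2K_1^2$;
\item[(iii)] $\sum_b\deg(b)^2\le K_1^3n$, where $b$ ranges over all vertices and $\deg(b)$ counts the in-neighbors of $b$ whose rows are good.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the clean lines and use Lemma \ref{clean}(ii). Given an outcome as in Lemma \ref{wide}, the expected number of arcs between clean lines that are dense but not wide is $o(nd)(K_1/pd)^2=o(m_1)$. The expected number of all arcs of $G$ between clean lines is $O(K_1m_1)$, so $O(K_1^{-0.1}m_1)$ lines are expected to violate the degree bound. The expectation of the sum in (iii), taken with clean rows, is $O(K_1^2n)$.

Let $N$ be the $0/1$ matrix of sparse arcs. Counting closed $4$-walks gives $\tr(NN^T)^2\le\kappa nd^3+2nd^2$. Since $\|N\|\le d$, we get $\tr(NN^T)^i\le2\kappa nd^{2i-1}$ for $i\ge2$. So the expected number of forbidden cycles on clean lines is $O_{K_1}(\kappa m_1)$.

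Remove the lines involved in any violation of (i) or (ii). Lemma \ref{clean}(i) and Markov's inequality complete the proof.
\end{proof}

Fix such an outcome. To \emph{thin} $Y$, replace it by a vertex of the polytope of matrices with the same line sums, no larger support, and $0\le Y_f\le q_f/K_1$. This gives another state. The entries strictly between their bounds form a forest, so there are fewer than $2m_1$ of them. Put
\[
\Gamma=A\cup\{f:Y_f\ge K_1^{-6}\}.
\]
This is a digraph on the units, with in- and out-degrees at most $K_1^7$. An arc outside $\Gamma$ whose entry is at its upper bound has $q_f<K_1^{-5}$. It is then the closer of an arc of $A$, or it meets a line with $z_v<K_1^{-5/2}$. Consequently
\begin{equation}\label{outside}
\sum_{f\notin F_1\cup\Gamma}P_f\le m_1/K_1^2 .
\end{equation}
In all later rounds we take the left side as the cost, so \eqref{outside} stays true.

The \emph{early} rounds of Step 2 are those that run to level $K_1/L_1$. An arc is \emph{sampled} if it belongs to $R$ in an early round.

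\begin{lemma}\label{few}
With probability at least $0.9$ both of the following hold. The early rounds add at most $m_1/L_1$ arcs that are not sampled. At most $m_1/K_1^2$ directed cycles of $\Gamma$ have a length $j\in[\delta K_1,K_1^2]$ and contain at least $0.99j$ sampled arcs of $\Lambda$.
\end{lemma}

\begin{proof}
The first quantity has expectation $O(m_1L_1^{-3})$. Any $i$ distinct arcs are all sampled with probability at most $(\sum_{\rm early}\tau\theta)^i\le K_1^{-0.9i}$.

View $\Lambda$ and $\Gamma$ as $m_1\times m_1$ matrices, and let $\|\cdot\|_j$ be the $j$th power mean of the singular values. For $j\le K_1^2$, every closed walk of length $2j$ in the bipartite graph $\Lambda$ traces a tree. There are at most $4^jK_1^{1.1j}$ such walks from each line. Hence $\|\Lambda\|_j\le\|\Lambda\|_{2j}\le2K_1^{0.55}$, while $\|\Gamma\|_j\le K_1^7$.

Choose the positions of $i=\lceil0.99j\rceil$ sampled arcs of $\Lambda$ on the cycle. By H\"older's inequality for traces, the expected number of such cycles of length $j$ is at most
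\[
2^j\,m_1\,(2K_1^{0.55})^i\,K_1^{7(j-i)}\,K_1^{-0.9i}\le m_1(4K_1^{-1/4})^j .
\]
Sum over $j\ge\delta K_1$ and apply Markov's inequality.
\end{proof}

\subsection{Short paths}

The exceptions in the last two lemmas are a small fraction of the units, but there are many more than $n/d$ of them. They are harmless only if almost all cycles contain $\Omega(K_1)$ units. We first prove this for most paths.

\begin{lemma}\label{long}
For every $\eta\in(0,1)$ there is $\delta_0>0$ such that the following holds. Run rounds of type (a) from any state at level $K_1$ to a level $K$. Then the expected fraction of paths with fewer than $\delta_0K_1/K$ units is $O(\eta+1/L)$.
\end{lemma}

\begin{proof}
We color some paths, without influencing the rounds, so that most final paths are colored but a short path is unlikely to be. Let $t_i=\sum_{j\ge i}\tau_j\le L_i$ be the time remaining before round $i$, with $t=0$ at the end. Put
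\[
\rho_i=\frac1{1+\eta(3+t_i)^2},\qquad \pi_i=\frac{\rho_{i+1}}{\rho_i(1+\tau_i(1-\rho_i))}.
\]
Since $|d\log\rho/dt|\le\frac23(1-\rho)$, we have $\pi_i\le1$. Color each unit independently with probability $\rho_0$. After round $i$, a path is colored if it contains a previously colored path and an independent coin, attached to its last vertex, succeeds. The coins of round $i$ succeed with probability $\pi_i$.

Given all the rounds, a final path with $k$ units is colored with probability at most
\[
k\rho_0\prod\pi_i\le k\exp\Bigl(-\sum\tau_i+\sum\tau_i\rho_i+\sum\tau_i^2\Bigr)=O_\eta(kK/K_1).
\]
Choose $\delta_0$ so that this is at most $1/2$ for $k<\delta_0K_1/K$. It suffices to show that the expected fraction of uncolored final paths is $O(\eta+1/L)$.

Index $Y$ by the current paths, let $\mathcal C$ be the set of colored paths, and put
\[
u_b=\sum_{a\in\mathcal C}Y_{ab},\qquad \Delta=\sum_b(\rho-u_b)_+ .
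\]
Then $|\mathcal C|\ge\rho m-\Delta$. Initially $u_b$ has variance at most $\theta$, so $\E\Delta/(\rho m)=O(\tau+\tau^2/\rho)$. We claim that each round satisfies, given the past,
\begin{equation}\label{color}
\E\frac{\Delta'}{\rho'm'}\le(1+O(\tau^2))\frac{\Delta}{\rho m}+O(\tau^2/\rho).
\end{equation}
As $1/\rho_i=O(L_i^2)$, the lemma follows from \eqref{color} and \eqref{sums}.

Let $\hat Y$ be $(1+\tau)Y$ with all hit lines set to zero. We have $Y'_f\le\hat Y_f+O(\tau^2)Y_f$ outside $O(|A|+|R\triangle S|)$ lines. Also $|Y'|\ge(1-\tau-O(\tau^2))m$, while $\E|\hat Y|\le(1-\tau+O(\tau^2))m$ because few lines are weak. Therefore $\E\sum_f|Y'_f-\hat Y_f|=O(\tau^2m)$.

Let $I_a$ indicate that the row of $a$ is not hit, its coin succeeds, and either $a\in\mathcal C$ or $R$ has an arc from $\mathcal C$ to $a$. Except for $O(|R\triangle S|)$ indices, $I_a=1$ implies that this row ends a colored path after the round. So for columns $b$ that are not hit, $\tilde u_b=(1+\tau)\sum_aY_{ab}I_a$ is a lower bound for $u'_b$, up to a total expected error $O(\tau^2m)$.

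The Efron--Stein inequality gives $\operatorname{Var}\tilde u_b=O(\sum_aY_{ab}^2)=O(\theta)$, and
\[
\E\tilde u_b\ge\pi\Bigl(u_b+\tau\sum_{a\notin\mathcal C}Y_{ab}u_a\Bigr)-O(\tau^2).
\]
Substitute $u_a\ge\rho-(\rho-u_a)_+$. If column $b$ is not weak, this yields
\[
\rho'-\E\tilde u_b\le\pi\Bigl((1-\tau\rho)(\rho-u_b)_++\tau\sum_aY_{ab}(\rho-u_a)_+\Bigr)+O(\tau^2).
\]
Such a column avoids being hit with probability at most $e^{-\tau+\tau^2}$. The columns that are weak, or hit but still free, contribute $O(\tau^2m)$ in expectation. Hence
\[
\E\Delta'\le e^{-\tau+\tau^2}\pi(1+\tau(1-\rho))\Delta+O(\tau^2m),
\]
which is \eqref{color}.
\end{proof}

\subsection{Analyzing the Worst Case}

Fix an outcome of Step 2 that satisfies Lemma \ref{few} and in which at most a $1/K_3$ fraction of the paths have fewer than $\delta K_1$ units. This is possible by Lemma \ref{long} with $1/K_2\ll\eta\ll1/K_3$. Let $B$ consist of the last rows of these short paths.

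In Step 3, apply Lemma \ref{round}(b) in each round to the rows of $B$ that are still free. Their fraction $\phi$ among the free rows becomes at most $(1+O(\tau^2))\phi+O(\tau^2L^{200}\theta)$. By \eqref{sums} and \eqref{size}, only $O(L_3^{200}n/d)$ rows of $B$ are free at level $K_3$.

An arc of a cycle cover is a \emph{link} if it is not in $F_1$. A quantity is \emph{negligible} if it is at most $\eps^2n/d$.

\begin{lemma}\label{cover}
There is a cycle cover $\sigma$ of $G$ with at most $3K_3n/d$ cycles that omits a negligible number of arcs of $F_1$. All but $4\eps^2n/d$ of its cycles contain at least $\delta K_1/200$ wide links that leave good rows.
\end{lemma}

\begin{proof}
Consider the state at level $K_3$. Call an arc $f$ \emph{illegal} if $f\notin F_1\cup\Gamma$, or if $f\notin F$ and $X_f\ge P_f/2$. By \eqref{outside}, the illegal arcs have $P$-weight at most $m_1/K_1^2+2K_3\zeta_3m_3$.

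Let $D=F\cup A$. Let $E$ consist of the legal arcs outside $D$ that join two paths whose last rows are in $B$. These arcs have $P_f\le2/K_3$ and meet $O(L_3^{200}n/d)$ lines. Apply Lemma \ref{finish} with $K=K_3/2$ and with cost $1$ on illegal arcs. Since $L^{200}e^{-L^{1/8}}\to0$, we obtain a cover $\sigma$ of $G$ in which the number of illegal arcs plus the number of cycles in $D\cup E$ is negligible.

An arc outside $F$ that shares a line with an arc of $F$ is illegal. So $\sigma$ omits a negligible number of arcs of $F$, and a cycle without illegal arcs is a union of whole paths of $F$. This proves the first sentence. We now discard four negligible families of cycles.

First, discard the cycles that have an illegal arc or lie in $D\cup E$. Each remaining cycle contains a path whose last row is not in $B$. Its links therefore form a cycle of $\Gamma$ of some length $j\ge\delta K_1$.

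Second, discard the at most $m_1/K_1^2$ cycles with $j>K_1^2$. Third, discard the at most $m_1/K_1^2$ cycles counted in Lemma \ref{few}.

Fourth, call a link of a remaining cycle \emph{bad} if it is not sampled or meets a line that is not good. At most $2m_1/L_1$ rows are free after the early rounds, so there are at most $4m_1/L_1$ bad links. Discard the cycles with at least $\delta K_1/200$ bad links. There are $O(n/(d\delta L_1))$ of them.

In a cycle that is left, more than $\delta K_1/100$ links are not sampled arcs of $\Lambda$. Each of these is bad or is a dense arc between good lines. By Lemma \ref{good}(i), at least $\delta K_1/200$ of them are wide and leave good rows.
\end{proof}

\subsection{Main Theorem}

\begin{restated}
For every $\eps>0$ and all large $d$, let $G$ be a $d$-regular digraph on $n$ vertices and $1\le s\le d/\eps$. If at least $\eps d|U|$ arcs leave every set $U$ of at most $s$ vertices, then $G$ has a cycle cover with at most $(1+\eps)n/s$ cycles.
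\end{restated}

\begin{proof}
Take $\sigma$ from Lemma \ref{cover} and make switches until none is possible. In the resulting cover $\sigma^*$, any two partners lie on the same cycle. At most $6K_3n/d$ arcs of $\sigma$ were removed. Hence the set $Z$ of arcs that belong to pieces but not to $\sigma^*$ has size at most $7K_3n/d$.

Call a wide link of $\sigma$ leaving a good row \emph{spoiled} if it is not in $\sigma^*$ or has at least $\eps ps$ partners in $Z$. An arc $(a',b')\in Z$ is a partner of at most $\deg(b')$ links leaving good rows, and the arcs of $Z$ have distinct heads. By Lemma \ref{good}(iii) and Cauchy--Schwarz, the number of spoiled links is at most
\[
\frac{6K_3n}d+\frac{\sqrt{|Z|K_1^3n}}{\eps ps}\le\frac{7K_3n}d .
\]
Since $K_3\ll\delta K_1$, all but $5\eps^2n/d$ cycles of $\sigma$ contain such a link that is not spoiled.

Deleting $Z$ breaks the pieces into at most $(1+3\eps)pn$ fragments, each lying on one cycle of $\sigma^*$. A cycle of $\sigma^*$ with an unspoiled wide link contains at least $(1-3\eps)ps$ fragments. The vertex set of every other cycle of $\sigma^*$ is a union of exceptional cycles of $\sigma$. So the number of cycles is at most
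\[
\frac{1+3\eps}{1-3\eps}\cdot\frac ns+\frac{5\eps^2n}d=(1+O(\eps))\frac ns .\qedhere
\]
\end{proof}

\section{Extensions to Oriented Graphs, Bipartite Graphs and Tours}\label{ext}

\begin{proof}[Proof of Corollary \ref{covers}]
A set $U$ spans at most $|U|^2$ arcs, and at most $|U|^2/2$ in an oriented graph. So Theorem \ref{main} applies with $s=(1-\eps)d$ and $s=2(1-\eps)d$, respectively. This proves parts 1 and 2.

For part 3, apply part 2 to an Eulerian orientation, which is $d/2$-regular. For part 4, follow \cite{LPY}: direct all edges outside the matching from one side to the other, and contract the matching. The result is a $(d-1)$-regular digraph on $n/2$ vertices, whose cycle covers are the required $2$-factors.

Disjoint unions of complete digraphs, regular tournaments, complete graphs and complete bipartite graphs show that the constants are best possible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tours}]
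Replace each edge by two opposite arcs, and combine Theorem \ref{main} with Proposition \ref{double}. In general take $s=(1-\eps)d$. In a triangle-free graph, Mantel's theorem permits $s=2(1-\eps)d$. In a $K_{t,t}$-free graph, $U$ spans $O_t(|U|^{2-1/t})$ edges by the K\H{o}v\'ari--S\'os--Tur\'an theorem, which permits $s=d/\eps$.

Examples needing $(1+\Omega(1/d))n$ edges appear in \cite{FRS}. For completeness we give one with the constant $2$. Let $k\in\{1,2\}$ have the parity of $d\ge3$. A \emph{gadget} is $K_{d+1}$ minus a matching of $(d-k)/2$ edges, together with a vertex $w$ joined to the ends of this matching. If $d$ is even, subdivide each edge of a connected $d$-regular graph by the vertex $w$ of a gadget. If $d$ is odd, join each vertex of a cycle to the vertices $w$ of $d-2$ gadgets.

With $g$ gadgets, the graph is $d$-regular and has $n=(d+2+O(1/d))g$ vertices. Each $w$ is a cut vertex, so a tour uses at least two edges on each side of it. The tour thus uses at least $d+2$ edges inside each gadget and two edges leaving it. Its length is at least $(d+4)g=(1+\frac{2-o(1)}d)n$.
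\end{proof}

\appendix

\section{Appendix: Few Fractional Variables}\label{apA}

Lemmas \ref{round} and \ref{finish} are proved by minimizing a potential. The lemma below shows that a minimizer has few fractional variables, because otherwise some feasible direction has negative curvature. Put $r=L^{16}$ and $\gamma=L^{-20}$.

Let $m\ge K/2$, and let $Y\ge0$ be a matrix whose support meets $O(m)$ lines. We consider only these lines and the arcs of $\supp Y$. Suppose that numbers $z_v\in[\zeta,1]$ and $\mu_f>0$ satisfy
\begin{equation}\label{hyp}
\tfrac14z_v\le y_v\le z_v,\qquad \sum_f\mu_f=O(m),\qquad Y_f\le2\theta z_uz_v\ \text{ for all $f=uv$ with }\mu_f<K .
\end{equation}
Let $\xi_1,\dots,\xi_N$ be variables. Each line $v$ and each arc $f$ has a linear form $\rho_v$ or $\rho_f$. This form is zero, or it is $\alpha\xi_k$ with $|\alpha|\le1$, in which case the line or arc \emph{carries} $\xi_k$. Assume the following.
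\begin{itemize}
\item Each variable is carried by at most two lines and at most one arc. If a row and a column carry the same variable, their coefficients have the same sign.
\item The lines of an arc carrying a variable carry no variable.
\item A line carrying a variable has $y_v\ge(1-\theta)z_v$.
\end{itemize}
For $\xi\in\mathbb R^N$ and a matrix $\dot Y$ supported on $\supp Y$, put
\[
M(\nu)=\sum_{f=uv}\mu_f\bigl(1+\nu\dot Y_f/Y_f\bigr)^r\bigl((1+\nu\rho_u)(1+\nu\rho_v)(1+\nu\rho_f)\bigr)^{1/2-r}.
\]

\begin{lemma}\label{core}
Let $H$ be a symmetric $N\times N$ matrix with zero diagonal and $\sum H_{kl}^2\le N$. If $N\ge L^{70}\theta m$, there is a pair $(\xi,\dot Y)$, satisfying any two prescribed homogeneous linear equations, such that $\dot Y$ has line sums $z_v\rho_v$ and
\[
M''(0)+\xi^TH\xi<\tfrac\gamma2\|\xi\|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Restoring the line sums.} Let $\mu(v)=\sum_{f\ni v}\mu_f$, and call $v$ an \emph{outlier} if $\mu(v)\ge K$. There are $O(\theta m)$ outliers. The stochastic matrix $T_{vu}=Y_{uv}/y_v$ on the lines is self-adjoint in $\ell^2(y)$. If $v$ is not an outlier then $T_{vu}\le8\theta$. Hence $\tr T^2=O(\theta m)$, and $T$ has $O(\theta m)$ eigenvalues of absolute value above $1/2$.

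Put $g_f=\rho_u+\rho_v+\rho_f$ and $w_v=(z_v/y_v)\rho_v-\sum_uT_{vu}g_{uv}$. If $v$ is not an outlier, the coefficients of the form $w_v$ are $O(\theta)$ and have absolute sum $O(1)$. So their squares sum to $O(\theta)$.

Restrict $\xi$ so that $w$ vanishes on outliers and is orthogonal to the eigenvectors just counted. Then $\varphi=\sum_{j\ge0}(-T)^jw$ solves $\varphi+T\varphi=w$, and
\[
\dot Y_f=Y_f(g_f+\varphi_f),\qquad\text{where }\varphi_f=\varphi_u+\varphi_v,
\]
has the required line sums. Require also that $\varphi$ vanish on outliers, and impose the two prescribed equations. This leaves a subspace $\mathcal V$ of codimension $k_0=O(\theta m)$.

\emph{The cost of the correction.} Let $\hat w$ be $w$ with the outlier coordinates set to zero, so that $\hat w=w$ on $\mathcal V$. By convexity, the squared coefficients of each $(T^j\hat w)_v$ sum to $O(\theta)$. Split the series for $\varphi$ after $j_0=\lceil L^7\rceil$ terms. On $\mathcal V$ the tail has $\ell^2(y)$-norm at most $2^{1-j_0}\|\hat w\|$, and $\mu(v)/y_v\le4K/\zeta$ off the outliers. Thus on $\mathcal V$,
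\[
\sum_f\mu_f\varphi_f^2\le Q(\xi):=4\sum_v\mu(v)\Bigl(\sum_{j<j_0}((-T)^j\hat w)_v\Bigr)^2+4\sum_vy_v\hat w_v^2 .
\]
The form $Q$ is positive semidefinite on $\mathbb R^N$ and has trace $O(L^{14}\theta m)$.

\emph{The curvature.} At most two of $\rho_u,\rho_v,\rho_f$ are nonzero. Call them $\rho_1,\rho_2$. The term of $f$ in $M''(0)$ is $\mu_f$ times
\[
(r^2-r)\varphi_f^2-rg_f\varphi_f-\tfrac14(\rho_1^2+\rho_2^2)-(2r-\tfrac12)\rho_1\rho_2 .
\]
Since $|rg_f\varphi_f|\le\frac18(\rho_1^2+\rho_2^2)+4r^2\varphi_f^2$, failure of the lemma would give $D\le H+C+5r^2Q$ on $\mathcal V$, where
\[
D(\xi)=\tfrac\gamma2\|\xi\|^2+\tfrac18\sum_f\mu_f(\rho_1^2+\rho_2^2),\qquad C(\xi)=-(2r-\tfrac12)\sum_f\mu_f\rho_1\rho_2 .
\]
The form $D$ is diagonal. Rescale the coordinates so that it becomes the identity. Then $H$ has trace zero and Frobenius norm at most $2\sqrt N/\gamma$. The form $C$ has norm at most $8r$, and its diagonal is nonpositive by the sign condition. The trace on $\mathcal V$ is the full trace minus the trace on $\mathcal V^\perp$. Therefore
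\[
N-k_0\le\frac{2\sqrt{k_0N}}\gamma+8rk_0+O\Bigl(\frac{r^2L^{14}\theta m}\gamma\Bigr).
\]
This gives $N=O(L^{66}\theta m)$, a contradiction.
\end{proof}

\section{Appendix: One Round}\label{apB}

We prove Lemma \ref{round}. Note that $\zeta'\ge K^{10}\zeta$. For (a) it is enough to prove the following statement.
\begin{quote}
$(*)$ Let $\Psi$ be a function on arc sets that changes by at most $1$ when an arc is added. Then some successor has $\Psi(F'\setminus F)\le\E\Psi(R)+O(\tau^2m)$.
\end{quote}
Indeed, $\Psi=0$ shows that successors exist. Now let $-\Psi$ be the Hamming distance to the family of all sets $F'\setminus F$ given by successors. Then $(*)$ says that the expected distance from $R$ to this family is $O(\tau^2m)$. We prove $(*)$ and (b) together.

\subsection{Configurations}

For a free line let $\delta_v=z_v-y_v$, which is its $X$-weight. While some free line has $0<y_v<z_v/4$, move its entries from $Y$ to $X$. Each such move lowers $\sum_{u:y_u>0}\delta_u$ by at least twice the weight moved. So the total weight moved is at most $K\zeta m$. Denote the resulting data by $X^0,Y^0,W^0,q^0$, and keep the notation $\delta_v$. Call $v$ \emph{defective} if $\delta_v>\theta\zeta'$. There are at most $\theta m$ defective lines.

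A \emph{configuration} has a sequence $J$ of \emph{finished} arcs, each available after its predecessors are added to $F$. It has a set of \emph{open} arcs, available for $F+J$, no two touching the same path of $F+J$. Finished and open arcs are \emph{chosen}. They have values $x_e$, and there is a matrix $Y\ge0$, subject to these rules.
\begin{itemize}
\item The arcs of $A$ with value at least $1-\zeta'$ begin $J$. The other arcs of $A$ that meet a defective line are open. Both kinds are \emph{frozen} at their original values.
\item All other chosen arcs lie in $A\cup\supp Y^0$ and meet no defective line. They have $x_e=1-\zeta'$ if finished, and $0\le x_e\le1-\zeta'$ if open.
\item $\supp Y\subseteq\supp Y^0$, the matrix $X^0+x+Y$ is doubly stochastic with cost $c\cdot P$, and $t:=|x|/m\le\tau$.
\end{itemize}
The given state yields a \emph{starting} configuration, with $t\le\tau^2$.

Take the closer of a finished arc in the forest preceding it, and the closer of an open arc in $F+J$. No arc is the closer of two chosen arcs. Define $z_v$ and $q_f$ as for states, using all chosen arcs, and put $W_f=Y_f/q_f$. Then $\zeta^3\le q_f\le1$ and $y_v=z_v-\delta_v$. If $v$ is not defective and $z_v\ge\zeta'$, then $y_v\ge(1-\theta)z_v$. Every other line keeps its starting values. So $y_v=0$ or $y_v\ge z_v/4$ on every line.

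\subsection{The potential}

Let $\beta_f=1+3\tau$ if $f$ is available for $F+J$, and $\beta_f=3$ otherwise. For $f\in\supp Y^0$ put
\[
\mu_f=\tau^2\,Y^0_f\,(q_f/q^0_f)^{1/2}\,(W_f/W_f^0)^r\,e^{-r\beta_ft}.
\]
For $(*)$, let $\bar\Psi=\E\Psi(\mathcal S)$. Here $\mathcal S$ is the union of two sets sampled with all choices independent. The first contains each chosen arc $e$ with probability $x_e$. The second contains each arc $f$ with probability $1-e^{-(\tau-t)Y^0_f}$. For (b), let instead
\[
\bar\Psi=\lambda e^t\sum_{a\in B}z_a,\qquad\lambda=\frac m{|B|+L^{200}\theta m}.
\]
With $\psi(x)=\log(1-x)-\frac43x^{3/2}$ and a large absolute constant $C_1$, choose a configuration that minimizes
\[
V=\sum_f\mu_f+\bar\Psi+\gamma\sum_{e\text{ chosen}}\psi(x_e)-C_1\tau mt .
\]
The minimum exists, since the configurations form finitely many compact sets on which $V$ is continuous. Dropping an open arc of value $0$ does not change $V$, and finishing one of value $1-\zeta'$ does not increase it. So we may assume $0<x_e<1-\zeta'$ for all open arcs.

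We take $K$ so large that $C_1\tau^2\le1$. The third term of $V$ lies in $[-\tau^2m,0]$, and $\bar\Psi$ varies by $O(m)$. Comparison with the starting configuration gives
\begin{equation}\label{compare}
\sum_f\mu_f=O(m),\qquad \bar\Psi\le\bar\Psi_{\rm start}+(C_1+2)\tau^2m .
\end{equation}
Call $f$ \emph{excessive} if $W_f>e^{\beta_ft+\tau^2}W_f^0$. For such an arc, since $r\tau^2=L^8$,
\begin{equation}\label{excess}
Y_f=\tau^{-2}\mu_f(q_f/q_f^0)^{1/2}(W_f/W_f^0)^{1-r}e^{r\beta_ft}\le\zeta^5\mu_f .
\end{equation}
So the excessive arcs have total weight at most $\zeta m$. If $W_f>2\theta$, then $f$ is excessive and $Y_f\ge\theta\zeta^3$, whence $\mu_f\ge K$. Thus \eqref{hyp} holds.

\subsection{There are few open arcs}

Give each of the $N$ open arcs $e$ that are not frozen a variable $\xi_e$. Let its two lines and its closer carry $x_e^{1/4}\xi_e$, and perturb $x_e$ to $x_e-\nu(1-x_e)x_e^{1/4}\xi_e$. Use the two prescribed equations of Lemma \ref{core} to fix $t$ and the cost. Together with $Y+\nu\dot Y$, this is a configuration for small $\nu$ of either sign, and $\sum\mu_f$ becomes $M(\nu)$.

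The second derivative of $\psi(x_e)$ is $-(\sqrt{x_e}+(1-x_e)^2)\xi_e^2\le-\xi_e^2/2$. In case (b), $\bar\Psi$ is affine in $\nu$. In case $(*)$ it is multilinear in the $x_e$, so its Hessian $H$ in the variables $\xi$ has zero diagonal. Adding $e$ changes $\Psi$ by at most $1$, so Bessel's inequality gives
\[
\sum_gx_g(1-x_g)(\partial_e\partial_g\bar\Psi)^2\le1\quad\text{for each }e .
\]
Also $H_{eg}^2\le\frac12\bigl(x_e(1-x_e)+x_g(1-x_g)\bigr)(\partial_e\partial_g\bar\Psi)^2$. Hence $\sum H_{eg}^2\le N$.

If $N\ge L^{70}\theta m$, Lemma \ref{core} gives $V''(0)<0$, contrary to minimality. So there are at most $N_0=2L^{70}\theta m$ open arcs, including the frozen ones.

\subsection{The minimizer has $t=\tau$}

Suppose that $t<\tau$. Call a path of $F+J$ \emph{busy} if an open arc touches it, or if one of its two free lines is defective or meets an arc with $W_f>2\theta$. There are $O(N_0)$ busy paths. A \emph{candidate} is an arc of $\supp Y$ that is available for $F+J$ and joins two paths that are not busy. Let $\omega_v\le1$ be the $Y$-weight of the candidates meeting $v$.

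Consider the free row of a path that is not busy. Apart from candidates, it carries $\delta_v$, arcs to free columns of busy paths, arcs to columns of finished arcs, and one arc of weight at most $2\theta$ to the start of its own path. The columns of finished arcs have total $Y$-weight at most $\zeta'm$. Therefore
\begin{equation}\label{omega}
\sum_{a\text{ a free row of }F+J}(1-\omega_a)=O(N_0),\qquad \dot t:=\frac1m\sum_a\omega_a\in[1-2\tau,1].
\end{equation}

For each candidate $e$, consider opening $e$ and moving weight $\nu Y_e$ from $Y_e$ to $x_e$. This is feasible for small $\nu\ge0$. We add up the right derivatives of $V$ over all candidates. The derivatives of $t$ add up to $\dot t$.

For $f=uv\in\supp Y$, the derivatives of $\log\mu_f$ add up to at most
\[
r\bigl(\omega_u+\omega_v+2\theta-\mathbf 1[f\text{ is a candidate}]-\beta_f\dot t\,\bigr),
\]
where $2\theta$ accounts for a candidate with closer $f$. If $f$ is available for $F+J$, then it is a candidate or one of $\omega_u,\omega_v$ is zero. The bracket is then at most $1+2\theta-(1+3\tau)(1-2\tau)<0$. Otherwise $\beta_f=3$, and the bracket is again negative. The $\psi$ terms also contribute negatively.

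In case (b), \eqref{omega} shows that $\bar\Psi$ contributes at most $\lambda e^t\sum_{a\in B}(z_a-\omega_a)=O(\lambda N_0)=O(\tau m)$. In case $(*)$ it contributes
\[
\sum_f\bigl(Y_f\mathbf 1[f\text{ is a candidate}]-\dot t\,Y_f^0\bigr)\,\E[\Psi(\mathcal S+f)-\Psi(\mathcal S)] .
\]
A candidate has $Y_f\le e^{2\tau}Y^0_f$ unless it is excessive or $q^0_f<1$. These exceptions have weight $O(|A|+\zeta m)$. The candidates have total weight at least $(1-2\tau)m$, and $|Y^0|\le m$. So the coefficients in the last display have absolute sum $O(\tau m)$.

The total derivative is at most $O(\tau m)-C_1\tau m\dot t$, with an implied constant independent of $C_1$. For large $C_1$ this is negative, a contradiction. Hence $t=\tau$.

\subsection{The successor}

Put $F'=F+J$, and let $A'$ be the set of open arcs. Move to $X^0$ the values of the finished arcs, and the entries of $Y$ on arcs that are excessive or not available for $F'$. An unavailable arc of $\supp Y$ meets a line of a finished arc or is the closer of one. So the new waste is at most $2K\zeta m+O(\zeta'm)\le K'\zeta'm'$.

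On the remaining arcs $q_f$ involves only open arcs, and $W_f\le e^{\tau+4\tau^2}W_f^0$. Since $t=\tau$, we have $|J|=\tau m+O(N_0)$. Thus we have a successor.

In case $(*)$, $\bar\Psi_{\rm start}=\E\Psi(R)+O(\tau^2m)$ and $\bar\Psi=\Psi(J)+O(N_0)$. In case (b), $\bar\Psi_{\rm start}\le\lambda e^{\tau^2}|B|$, and at most $e^{-\tau}\bar\Psi/\lambda+N_0$ rows of $B$ are free. Both conclusions now follow from \eqref{compare}. \qed

\section{Appendix: Completing the Cover}\label{apC}

We prove Lemma \ref{finish}. We first make the lines served by $E$ almost integral, and then run the rounds on these lines alone. Put $\omega=K^{-1/4}$ and $K_*=e^{L^{1/8}}$. In this appendix $\theta,\zeta,r,\gamma$ are the parameters of level $\sqrt K$.

\subsection{Rounding the line sums}

Restrict $P$ to $E$, and repeatedly erase a line whose sum lies in $(0,\omega)$. Call the result $Y^0$, and put $X^0=P-Y^0$. Then $X^0$ has weight at most $\omega m_0$ on $E$. Every cycle in $D\cup E$ uses an arc of $E$, so Birkhoff's theorem finishes the proof if $Y^0=0$. Otherwise $m_0\ge\omega K\ge\sqrt K$.

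Consider pairs $X,Y\ge0$, supported within $\supp X^0$ and $\supp Y^0$, such that $X+Y$ is doubly stochastic. Require that $X$ have the same cost and the same weight on $E$ as $X^0$, and that $z_v:=y_v\ge\zeta$ on every line meeting $\supp Y^0$. Put $q_f=z_uz_v$ and $W_f=Y_f/q_f$, so that $W^0_f\le1/(K\omega^2)=\theta$. Minimize
\[
\sum_f\mu_f+\gamma\sum_v\log z_v,\qquad\mu_f=Y_f^0(q_f/q_f^0)^{1/2}(W_f/W^0_f)^r,
\]
where the sums range over $\supp Y^0$ and its lines. At the minimum $\sum\mu_f\le2m_0$. As in \eqref{excess}, the arcs with $W_f>2\theta$ have $\mu_f\ge\sqrt K$ and total weight at most $\zeta m_0$. So \eqref{hyp} holds at level $\sqrt K$.

In each component of the bipartite graph $\supp X$, pair up all but at most one of the lines with $\zeta<z_v<1$. For a pair $u,v$, alternately add and subtract $\nu\min(z_u,z_v)\xi_k$ along a $u$--$v$ path in $\supp X$. This changes only the line sums at $u$ and $v$, and in the same direction if one is a row and the other a column. The second derivative of $\gamma\sum\log z_v$ is at most $-\gamma\|\xi\|^2$. By Lemma \ref{core} with $H=0$, there are at most $L^{70}\theta m_0$ pairs.

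Put $z_v=0$ on the lines that do not meet $\supp Y^0$. In each component the rows and the columns have the same total $X$-weight, so a signed sum of the $z_v$ is an integer. The distance of an unpaired $z_v$ from the integers is thus at most the sum of the distances of the others in its component. Hence
\begin{equation}\label{integral}
\sum_v\min(z_v,1-z_v)\le\omega m_0 .
\end{equation}

\subsection{Contracting the live lines}

Call $v$ \emph{live} if $z_v\ge1/2$. Match a live column $b$ to a live row $a$ if $D$ has a path from $b$ to $a$, possibly trivial, none of whose arcs meets a live line. No line is matched twice. By \eqref{integral}, the numbers of live rows and live columns differ by $O(\omega m_0)$. Pad the smaller side with empty lines, extend the matching to a perfect one, and give matched lines a common index. Let $m\le m_0$ be the number of indices.

Let $Y^*$ be the $m\times m$ matrix obtained by restricting $Y$ to the live lines and erasing the diagonal and the entries above $2\theta$. Then $|Y^*|\ge m-O(\omega m_0)$. We claim that there are a linear forest $F^*$ on the indices and a matrix $Y^{**}\ge0$, with the line sums of $Y^*$ and no larger support, such that $Y^{**}$ has weight $O(m_0/K_*)$ outside $F^*$.

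If $m\le m_0/K_*$, take $F^*=\emptyset$. Otherwise add a matrix $X^*\ge0$ that makes $Y^*$ doubly stochastic. Since $\zeta(K_*)=e^{-L^{7/8}}$, we have $|X^*|=O(\omega m_0)\le K_*\zeta(K_*)m$. So this is a state at level $K_*$ with $F=A=\emptyset$. Take successors until the level is bounded by an absolute constant. By \eqref{sums}, the final forest $F^*$ has $O(m/K_*)$ paths, and the final matrix $P^*$ has weight $O(m/K_*)$ outside $F^*$. The definition of a successor shows that $Y^{**}=P^*-X^*$ is as claimed.

Replace $Y^*$ by $Y^{**}$ in $X+Y$, and call the result $\tilde P$. It is doubly stochastic, is supported within $\supp P$, and has cost $c\cdot P$. Call an arc \emph{charged} if it is not in $F^*$ and it lies in $E$ or meets a live line. By \eqref{integral} and the claim, the charged arcs have $\tilde P$-weight $O(\omega m_0+m_0/K_*)=O(m_0/K_*)$.

Suppose that a cycle in $D\cup E$ has no charged arc. As $D$ is acyclic, the cycle consists of arcs of $F^*$ joined by paths of $D$ whose arcs meet no live line. Each such path leads from a live column to its matched row. So $F^*$ contains a cycle on the indices, which is impossible.

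Thus every cycle in $D\cup E$ has a charged arc. A random permutation with expectation $\tilde P$ satisfies the inequality of Lemma \ref{finish} in expectation, and so some permutation satisfies it. \qed

\end{document}
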